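\documentclass[12pt]{article}
\usepackage{amssymb}
\usepackage{latexsym}

\newenvironment{rmk}{\begin{trivlist}\item[]{\bf Remark:} }
{\end{trivlist}}
\newenvironment{ex}{\begin{trivlist}\item[]{\bf Example:} }
{\end{trivlist}}
\newenvironment{prf}{\begin{trivlist}\item[]{\bf Proof:} }
{\hfill $\Box$ \end{trivlist}}
\newtheorem{thm}{Theorem}
\newtheorem{prp}[thm]{Proposition}

\newcommand{\lie}[1]{\mathfrak{#1}}
\def\Ad{\mathop{\rm Ad}\nolimits}
\def\Lie{\mathop{\rm Lie}\nolimits}
\def\Harm{\mathop{\rm Harm}\nolimits}
\def\dist{\mathop{\rm dist}\nolimits}
\newcommand{\C}{\mathbf{C}}
\newcommand{\CP}{{\mathbf C}{\rm P}}
\newcommand{\LG}{{\cal G}}
\newcommand{\LU}{{\cal U}}
\newcommand{\Hor}{{\cal H}}

\begin{document}
\title{The components of the space of harmonic two-spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We show that two harmonic maps from $S^2$ to an irreducible, simply connected, compact symmetric space can be joined by a path of harmonic maps if and only if they are homotopic and have the same energy. For a simple Lie group the only deformation invariant is therefore an integer $d$, the Wess-Zumino integral of the associated loop of flat connections. We also describe the higher homotopy groups in a range of dimensions. For based maps to $SU(n)$ they are those of $BU(d)$.
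\end{abstract}

\section{Introduction}

A harmonic map from a Riemann surface to a compact Lie group or symmetric space comes with a loop of flat connections. On the $2$-sphere these can all be trivialized, giving a map from $S^1\times S^2$ to the group. Hitchin \cite{Hit} followed the Wess-Zumino term round this loop and found that its total change is a fixed multiple of the energy. (For a recent use of the idea see \cite{HHT}.) The energy of a harmonic sphere is thus a topological invariant of the loop, and cannot change in a continuous family. The question we take up here is whether there is any further obstruction to deforming one harmonic sphere into another.

The problem of finding the components of the space of harmonic spheres goes back to the 1980s. Verdier \cite{Ver} and Loo \cite{Loo} showed that maps of given energy to $S^4$ form a connected space. Kotani \cite{Kot} and Guest and Ohnita \cite{GO} extended this to $S^n$, and the fundamental groups were then computed in \cite{FGKO}. For $\CP^n$ the components are labelled by energy and degree, by \cite{GO} and Crawford \cite{Cr}, and Mukai \cite{Muk} has results for quaternionic projective space. For a general target, Burstall and Guest \cite{BG} deform any harmonic sphere to one which is invariant under a circle action. These invariant maps fall into many algebraic types, and it remains to decide which of them can be joined; see \cite{Gu} for a survey. As far as we know there has been no general answer, even for the unitary groups or the complex Grassmannians.

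We give the answer for every irreducible, simply connected, compact symmetric space $N$. If $N$ is not Hermitian symmetric, and in particular if it is a simple Lie group, any harmonic sphere can be deformed through harmonic maps to a branched covering of one fixed totally geodesic $2$-sphere. There is then exactly one component for each degree $d\ge 0$ of the covering. If $N$ is Hermitian but not a projective space, the $2$-sphere is replaced by $S^2\times S^2$ and there is one component for each pair of degrees. For $\CP^n$ we quote the known result.

The loop of flat connections is a holomorphic curve in an infinite-dimensional flag manifold $X$, and the Wess-Zumino integral is its degree. The plan of first moving a curve into general position and then applying a flow is due to Guest and Ohnita, and the use of the loop parameter to produce a flow is in \cite{BG}. We run that flow in the opposite direction, along cells of finite codimension. As it stands it then contracts the big cell of \cite{DPW} to a point, and all the energy is lost in bubbles where the curve crosses the complementary divisor. The new step is to tilt the flow, so that it contracts a larger open set, whose complement has codimension at least two, onto a projective line or another small flag manifold. A generic translate of the curve lies in this open set, and its degree survives.

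Other choices of tilt give a theorem of Lefschetz type, with a range of dimensions that can be read off from the affine Dynkin diagram. For the space of based harmonic spheres of degree $d$ in $SU(n)$ we find
$$\pi_k\cong \pi_{k-1}(U(d))\qquad (1\le k\le 2[n/2]-2).$$

\section{The Wess-Zumino integral}

Let $N=G/K$ be an irreducible, simply connected, compact symmetric space. We take $G$ to be compact and simply connected, with $K$ the fixed point set of an involution $\sigma$, so that $K$ is connected. Either $G$ is simple, or $G=H\times H$ and $N$ is the simple group $H$. Write $\lie{g}=\lie{k}\oplus\lie{p}$ for the eigenspace decomposition, and fix an inner product invariant under $G$ and $\sigma$. We regard $G$ as a group of unitary matrices and denote complexifications by a superscript $c$.

Let $\LG$ be the Banach Lie group of loops $\gamma:S^1\rightarrow G^c$ of Sobolev class $H^1$ satisfying $\gamma(-\lambda)=\sigma(\gamma(\lambda))$. It is connected because $G^c$ is simply connected. We need three subgroups:
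\begin{itemize}
\item $\LU$, the loops with values in $G$,
\item $\LG^+$, the loops which extend holomorphically to $\vert\lambda\vert<1$,
\item $\LG^-$, the loops which extend holomorphically to $\vert\lambda\vert>1$ with $\gamma(\infty)=e$.
\end{itemize}
The last is contractible, by rescaling $\lambda$. Let $X=\LG/\LG^+$, a complex Banach manifold with base point $o$. We use two standard factorization theorems (\cite{PS}, Chapters 7 and 8, and for twisted loops \cite{DPW}, Section 2):
\begin{itemize}
\item the natural map $\LU/K\rightarrow X$ is a diffeomorphism,
\item $n\mapsto n\cdot o$ is a biholomorphism from $\LG^-$ onto an open set $V\subset X$, the {\it big cell}, whose complement is locally the zero set of a holomorphic function.
\end{itemize}
By the first, evaluation at $\lambda=1$ defines a smooth map $\pi:X\rightarrow N$.

The subspace $\lambda^{-1}\lie{p}^c+\Lie\LG^+$ is preserved by $\LG^+$, so it defines a $\LG$-invariant holomorphic subbundle of $TX$. A holomorphic map from a Riemann surface to $X$ is {\it horizontal} if it is tangent to this subbundle. Let $\Sigma$ be a compact connected Riemann surface with base point $z_0$. For $A\subseteq X$ we write $\Hor(A)$ for the space of horizontal maps $f:\Sigma\rightarrow A$ with $f(z_0)=o$, in the compact-open topology.

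Given $\varphi:\Sigma\rightarrow N$, choose a local lift $F$ to $G$ and write $F^{-1}dF=\psi_{\lie{k}}+\psi_{\lie{p}}$. Then $\varphi$ is harmonic if and only if the connections
\begin{equation}
A(\lambda)=\psi_{\lie{k}}+\lambda^{-1}\psi_{\lie{p}}^{1,0}+\lambda\psi_{\lie{p}}^{0,1}
\label{family}
\end{equation}
are flat for all $\lambda\in S^1$ \cite{Uh,DPW}. Let $\Harm_*(\Sigma,N)$ be the space, with the $C^\infty$ topology, of harmonic maps with $\varphi(z_0)=eK$ for which all these connections have trivial holonomy. For $\Sigma=S^2$ the condition on holonomy is empty. The following correspondence is well known.

\begin{prp} \label{corr} The map $f\mapsto \pi\circ f$ is a homeomorphism from $\Hor(X)$ to $\Harm_*(\Sigma,N)$.
\end{prp}
\begin{prf} Given $\varphi$, solve $F_\lambda^{-1}dF_\lambda=A(\lambda)$ with $F_\lambda(z_0)=F(z_0)\in K$. By uniqueness $F_1=F$ and $F_{-\lambda}=\sigma F_\lambda$. A change of local lift multiplies $F_\lambda$ on the right by a $K$-valued function, so $f=F_\lambda\cdot o$ is defined on all of $\Sigma$. It is holomorphic and horizontal by (\ref{family}), and it depends continuously on $\varphi$.

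Conversely, let $F_\lambda$ be a local lift to $\LU$ of $f\in\Hor(X)$. The $(0,1)$ part of $F_\lambda^{-1}dF_\lambda$ has no negative powers of $\lambda$, and the $(1,0)$ part has none below $\lambda^{-1}$. This form is real and twisted, so it has the shape (\ref{family}). Hence $\pi\circ f$ is harmonic and $f$ is the curve just constructed. Uniform convergence of holomorphic maps implies smooth convergence, so $\pi\circ f$ depends continuously on $f$.
\end{prf}

Let $\Omega(\xi_1,\xi_2,\xi_3)=\langle \xi_1,[\xi_2,\xi_3]\rangle$ be the closed bi-invariant $3$-form on $G$. For $f\in \Hor(X)$ the product $\Phi=F_\lambda F_1^{-1}$ is independent of the local lift and defines a map $S^1\times\Sigma\rightarrow G$. The next result is Hitchin's calculation (\cite{Hit}, Section 3) in the form that we need.

\begin{prp} \label{wz} The energy $E=\frac{1}{2}\int_\Sigma\vert d\varphi\vert^2$ of $\varphi=\pi\circ f$ is given by
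$$4\pi E=\int_{S^1\times\Sigma}\Phi^*\Omega.$$
In particular $E$ is constant along any path in $\Harm_*(\Sigma,N)$.
\end{prp}
\begin{prf} Put $\lambda=e^{i\theta}$ and $\Phi^{-1}d\Phi=a+b\,d\theta$. Then
$$a=\Ad(F_1)\left((\cos\theta-1)\psi_{\lie{p}}+\sin\theta\ast\psi_{\lie{p}}\right),$$
so that $\langle a\wedge\partial_\theta a\rangle=(1-\cos\theta)\vert d\varphi\vert^2\,{\rm vol}$. The Maurer-Cartan equation gives $da=-[a_x,a_y]\,dx\wedge dy$ and $\partial_\theta a=db+[a,b]$ on each copy of $\Sigma$. By Stokes' theorem
$$\int_\Sigma\langle a\wedge\partial_\theta a\rangle=\int_\Sigma\langle da,b\rangle+2\int_\Sigma\langle [a_x,a_y],b\rangle\,dx\wedge dy=\int_\Sigma\langle b,[a_x,a_y]\rangle\,dx\wedge dy.$$
Integrating over $\theta$ gives the formula. Since $\Omega$ is closed, the integral depends only on the homotopy class of $\Phi$.
\end{prf}

\section{Cells and general position}

Let $T\subset K^c$ be the complexification of a maximal torus of $K$, with Lie algebra $\lie{t}$. The Laurent polynomials in $\Lie\LG$ form a dense subalgebra. It splits into $\lie{t}$ and {\it root spaces}, a root being a pair consisting of a weight of $\lie{t}$ and a degree in $\lambda$. Its structure is described by Kac (\cite{Kac}, Chapters 7 and 8):
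\begin{itemize}
\item There are simple roots $\alpha_i$, $i\in I$, which form a basis of $\lie{t}^*\oplus\C$ and have a connected Dynkin diagram of affine type. Every root is a combination of them with integer coefficients all of one sign.
\item The root vectors $e_i,f_i$ of $\pm\alpha_i$ generate a copy of $\lie{sl}(2,\C)$, and together these copies generate all the Laurent polynomials.
\item Each $\alpha_i$ has degree $0$ or $1$. Let $J\subseteq I$ be the set of nodes of degree $1$. If $N$ is not Hermitian, $J$ is a single node. If $N$ is Hermitian, the diagram is the extended diagram of $G$ and $J=\{0,j\}$, where $0$ is the extra node and $\alpha_j$ has coefficient $1$ in the highest root.
\end{itemize}
For a group $N=H$ we have the ordinary loop algebra of $H$, and $J=\{0\}$.

Let $L_i$ be a copy of $SL(2,\C)$, mapped to $\LG$ by integrating $e_i,f_i$. Let $W$ be the affine Weyl group, with generators $s_i$ and length function $\ell$. Representing $s_i$ by the usual element of $L_i$, each $w\in W$ has a representative in $\LG$ which is unique modulo $T$. So the point $o_w=w\cdot o$ is well defined. For $i\notin J$ the group $L_i$ maps to $K^c$ and fixes $o$.

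For a proper subset $S\subset I$, let $\lie{m}_S$ be the sum of $\lie{t}$ and the root spaces of all roots in the span of $\{\alpha_i:i\in S\}$. This is a finite-dimensional reductive algebra with Dynkin diagram $S$. Let $\lie{r}_S$ be the closed span of the remaining negative root spaces. Denote by $M_S$ and $R_S$ the groups generated by the exponentials of these two algebras. Then $M_S$ normalizes $R_S$, and $P_S=R_SM_S$ is the group generated by $\exp(\lie{r}_S\oplus\lie{m}_S)$. Put $B=P_\emptyset$. We have $\LG^-\subset B\subset\LG^-K^c$ and $B\subseteq P_S$. In particular $B\cdot o=V$, and
$$O_S=P_S\cdot o=\bigcup_{m\in M_S}m\cdot V$$
is an open subset of $X$. Its complement is locally the common zero set of a family of holomorphic functions.

The {\it cells} are the orbits $C_w=B\cdot o_w$. The next two propositions contain what we need of the Birkhoff decomposition, and we include the short proofs.

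\begin{prp} \label{step} Let $x\in C_w$ and $i\in I$, and let $w'$ be the shorter of $w$ and $s_iw$. Then $gx\in C_w\cup C_{s_iw}$ for all $g\in L_i$, and $gx\in C_{w'}$ for all $g$ outside a proper algebraic subset of $L_i$.
\end{prp}
\begin{prf} Write $M_i,R_i$ for the groups belonging to $S=\{i\}$, and let $B_i=T\exp(\C f_i)$, so that $B=R_iB_i$. Then $x=rh\cdot o_{w'}$ with $r\in R_i$ and $h\in M_i$. Since $L_i$ normalizes $R_i$, we have $gx\in R_i\,gh\cdot o_{w'}$. Now
$$M_i=B_i\exp(\C e_i)\,\cup\, B_is_i.$$
The root $w'^{-1}\alpha_i$ is positive, so its root space lies in $\Lie\LG^+$, and $\exp(\C e_i)$ fixes $o_{w'}$. Thus $gx\in C_{w'}$ if $gh$ lies in the first piece, and $gx\in C_{s_iw'}$ if it lies in the second. The second alternative confines $g$ to one coset of a Borel subgroup of $L_i$.
\end{prf}

From now on suppose that $J\subseteq S\ne I$, and define
$$c=c(S)=1+\dist(J,I\setminus S)\ge 2,$$
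where distance is the number of steps in the Dynkin diagram.

\begin{prp} \label{cells} Any compact subset of $X$ is covered by cells $C_w$ with $\ell(w)$ bounded. If $\ell(w)<c$ then $C_w\subset O_S$.
\end{prp}
\begin{prf} Consider the closure of the subgroup of $\LG$ generated by the $L_i$. By the Trotter formulae for sums and commutators, the one-parameter subgroups lying in it are those of a closed Lie subalgebra. This subalgebra contains the Laurent polynomials and so is all of $\Lie\LG$. Since $\LG$ is connected, the $L_i$ generate a dense subgroup. The open sets $g_n\cdots g_1V$, with each factor in some $L_i$, therefore cover $X$. By Proposition \ref{step} such a set is contained in the union of the cells with $\ell(w)\le n$. This proves the first statement.

For the second, we may replace $w$ by the shortest element of its coset modulo the group generated by $\{s_i:i\notin J\}$, since this does not change $o_w$. Consider the set of nodes occurring in a reduced word for $w$. Each connected component of this set meets $J$, for otherwise its letters could be commuted to the right and deleted. If some node outside $S$ occurred, the set would contain a path from that node to $J$, giving $\ell(w)\ge c$. So only nodes of $S$ occur. Hence $w$ is represented in $M_S$ and $C_w\subset P_S\cdot o$.
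\end{prf}

We now prove a substitute for Kleiman's theorem on generic translates \cite{Kl}. Given a sequence of nodes $i_1,\dots,i_n$, put $L=L_{i_1}\times\cdots\times L_{i_n}$. For $g\in L$ write $\hat g=g_n\cdots g_1\in\LG$.

\begin{prp} \label{codim} For any compact set $Q\subset X$ there is a sequence of nodes such that, for every $x\in Q$, the analytic set
$$Z_x=\{g\in L:\hat gx\notin O_S\}$$
has complex codimension at least $c$ in $L$.
\end{prp}
\begin{prf} A sequence of nodes defines {\it walks} in $W$. At the node $i$, a walk which has reached $w$ either takes an {\it ordinary} step, to the shorter of $w$ and $s_iw$, or an {\it exceptional} step, to the longer. We claim the following. If $x\in C_w$, and every walk from $w$ with fewer than $r$ exceptional steps ends at an element of length less than $c$, then $Z_x$ has codimension at least $r$.

We use induction on $n$. For $n=0$ and $r\ge 1$ the set $Z_x$ is empty by Proposition \ref{cells}. For $n>0$, project $Z_x$ to the first factor $L_{i_1}$. The fibre over $g_1$ is the set $Z_{g_1x}$ for the remaining sequence. By Proposition \ref{step} and the inductive hypothesis, all the fibres have codimension at least $r-1$. Those outside a proper algebraic subset of $L_{i_1}$ have codimension at least $r$. The claim follows.

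Now let $Q$ be covered by cells with $\ell(w)\le\ell_0$. Take the sequence consisting of $\ell_0+2c$ rounds, each of which lists all the nodes. Consider a walk starting at length at most $\ell_0$, with fewer than $c$ exceptional steps. An ordinary step never increases the length, and an exceptional step increases it by at most one. A round consisting of ordinary steps strictly decreases the length unless it starts at the identity. There are more than $\ell_0+c$ such rounds, so the walk passes through the identity. Its final length is then less than $c$, and the claim applies with $r=c$.
\end{prf}

\section{A contraction}

The orbit $Y_S=M_S\cdot o$ is a compact flag manifold of $M_S$. Its isotropy algebra at $o$ is the part of $\lie{m}_S$ of non-negative degree. If no root of $\lie{m}_S$ has degree greater than $1$, every holomorphic curve in $Y_S$ is horizontal.

\begin{prp} \label{flow} The space $\Hor(Y_S)$ is a strong deformation retract of $\Hor(O_S)$.
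\end{prp}
\begin{prf} The simple roots form a basis, so there are a Hermitian matrix $\eta\in\lie{t}$ and a real number $\nu$ such that
$$\alpha_i(\eta)+\nu\deg\alpha_i=\left\{\begin{array}{ll}0&(i\in S)\\ 1&(i\notin S).\end{array}\right.$$
Any matrix-valued loop is an orthogonal sum of terms $\lambda^k\gamma$ with $[\eta,\gamma]=\mu\gamma$. Give such a term the {\it height} $-(\mu+\nu k)$. Heights add under multiplication, so the $H^1$ loops whose terms all have non-negative height form a Banach algebra ${\cal A}$.

For $0\le t\le 1$ let $\rho_t$ be the operator on ${\cal A}$ which multiplies a term of height $h$ by $t^h$, with $0^0=1$. Each $\rho_t$ is an algebra homomorphism of norm at most one. By dominated convergence $\rho_t(\gamma)$ is jointly continuous in $t$ and $\gamma$.

The algebra $\lie{m}_S$ has height zero and the root spaces in $\lie{r}_S$ have positive height. Since $\rho_t$ commutes with the exponential map, it follows that $P_S\subset{\cal A}$, that $\rho_t$ maps $P_S$ to itself and fixes $M_S$ pointwise, and that $\rho_0(P_S)=M_S$. Moreover $\rho_t$ introduces no new powers of $\lambda$, so it maps each of $\LG^-$ and $P_S\cap\LG^+$ to itself. We may therefore define
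$$\rho_t:O_S\rightarrow O_S,\qquad \rho_t(p\cdot o)=\rho_t(p)\cdot o\quad(p\in P_S).$$
Then $\rho_1$ is the identity, $\rho_0$ takes values in $Y_S$, and every $\rho_t$ fixes $Y_S$ pointwise.

The open sets $mV$ with $m\in M_S$ cover $O_S$, and on $mV$ we have
$$\rho_t(mn\cdot o)=m\rho_t(n)\cdot o\qquad(n\in\LG^-).$$
This shows that $\rho_t(x)$ is continuous in $(t,x)$ and holomorphic in $x$. A holomorphic curve $mn(z)\cdot o$ is horizontal exactly when $n^{-1}dn$ takes values in $\lambda^{-1}\lie{p}^c$. This space is mapped to itself by $\rho_t$, and
$$\rho_t(n)^{-1}d\rho_t(n)=\rho_t(n^{-1}dn).$$
So $\rho_t$ takes horizontal curves to horizontal curves, and $f\mapsto\rho_t\circ f$ is the required retraction.
\end{prf}

\begin{rmk} The form $n^{-1}dn$ is the meromorphic potential of \cite{DPW}. When $S=J$ is a single node, the deformation keeps the highest weight component of the potential and scales all the others to zero. The condition that the curve lies in $O_S$ is what guarantees that no bubbles form at the poles.
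\end{rmk}

\section{Deformations of harmonic maps}

Recall that a map is {\it $m$-connected} if, for all base points, it is bijective on $\pi_k$ for $k<m$ and surjective on $\pi_m$. Our main tool is the following.

\begin{thm} \label{lef} Let $\Sigma$ be a compact connected Riemann surface, let $J\subseteq S\ne I$, and put $c=1+\dist(J,I\setminus S)$. Then the map
$$\Hor(Y_S)\rightarrow\Harm_*(\Sigma,N),\qquad f\mapsto\pi\circ f$$
is $(2c-3)$-connected. In particular it is always bijective on path components and surjective on fundamental groups.
\end{thm}
\begin{prf} By Propositions \ref{corr} and \ref{flow} it is enough to prove the following. Let $k\le 2c-3$, and let $f_b\in\Hor(X)$ be a continuous family parametrized by the disc $D^k$, with $f_b\in\Hor(O_S)$ for $b\in\partial D^k$. Then the family can be deformed into $\Hor(O_S)$, keeping its boundary fixed.

Apply Proposition \ref{codim} to the compact set $Q=\bigcup_bf_b(\Sigma)$. Let $U\subset L$ be a coordinate ball around the identity, so small that $\hat g\cdot o\in V$ for $g\in U$. Write $\hat g\cdot o=n(g)\cdot o$ with $n(g)\in\LG^-$, and define
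$$g\ast f=n(g)^{-1}\hat g\,f.$$
This is a horizontal curve which takes $z_0$ to $o$. It depends continuously on $(g,f)$, and $e\ast f=f$. Since $\LG^-\subset P_S$ preserves $O_S$, the curve $g\ast f$ lies in $O_S$ if and only if $\hat gf$ does.

For fixed $b$, the set
$$\{(g,z)\in U\times\Sigma:\hat gf_b(z)\notin O_S\}$$
is analytic. Its fibre over each $z\in\Sigma$ has codimension at least $c$, so the set itself does. By Remmert's proper mapping theorem its projection $Z_b\subset U$ is a closed analytic set of complex codimension at least $c-1$. Hence $U\setminus Z_b$ is non-empty and $(2c-4)$-connected.

Since $\Sigma$ is compact, the set
$${\cal W}=\{(b,g)\in D^k\times U:g\ast f_b\in\Hor(O_S)\}$$
is open. Its projection to $D^k$ is therefore a Serre microfibration, with fibres $U\setminus Z_b$. A Serre microfibration whose fibres are $m$-connected is an $(m+1)$-connected map (\cite{GRW}, Section 2). Thus ${\cal W}$ is $(2c-4)$-connected. (For $c=2$ this is the elementary fact that ${\cal W}$ is connected.)

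As $k-1\le 2c-4$, the map $y\mapsto(y,e)$ from $\partial D^k$ to ${\cal W}$ extends to a map $y\mapsto(b(y),g(y))$ from $D^k$ to ${\cal W}$. In the convex set $D^k\times U$ this extension is homotopic to $y\mapsto(y,e)$ relative to the boundary. So the family $g(y)\ast f_{b(y)}$, which lies in $\Hor(O_S)$, is homotopic to the given one relative to the boundary.
\end{prf}

\section{Harmonic maps of the $2$-sphere}

Let $\Harm(S^2,N)$ be the space of all harmonic maps, without base point condition, in the $C^\infty$ topology. When $N$ is Hermitian we write $\omega$ for its K\"ahler form.

\begin{thm} \label{main} Let $N$ be an irreducible, simply connected, compact symmetric space. Two harmonic maps $S^2\rightarrow N$ lie in the same path component of $\Harm(S^2,N)$ if and only if they are homotopic and have the same energy. More precisely, there is a constant $E_0>0$ with the following properties.
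\begin{itemize}
\item If $N$ is not Hermitian, the energies are the numbers $dE_0$ with $d=0,1,2,\dots$. The maps of energy $dE_0$ form a single path component, which contains the $d$-fold branched coverings of a fixed totally geodesic $2$-sphere.
\item If $N$ is Hermitian and not a complex projective space, there is exactly one path component for each pair of integers $d',d''\ge0$, and it consists of the maps with
$$E=(d'+d'')E_0,\qquad\int_{S^2}\varphi^*\omega=(d'-d'')E_0.$$
It contains maps into a fixed totally geodesic $S^2\times S^2$ which are holomorphic of degree $d'$ in one factor and antiholomorphic of degree $d''$ in the other.
\end{itemize}
\end{thm}
\begin{prf} We have $\Harm(S^2,N)=G\times_K\Harm_*(S^2,N)$ with $G$ and $K$ connected, so the based and unbased spaces have the same path components. The homotopy class is constant on each component, and so is the energy by Proposition \ref{wz}. For $N=\CP^n$ the converse is classical when $n=1$ and is the theorem of \cite{GO,Cr} when $n\ge2$. In every other case $J\ne I$, and we apply Theorem \ref{lef} with $S=J$.

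Suppose $N$ is not Hermitian, so that $J=\{j\}$ and $Y_J=\CP^1$. This is the orbit of the subgroup $SU(2)\subset L_j$, which maps to $\LU$. Evaluation at $\lambda=1$ takes $SU(2)$ to a $\sigma$-invariant subgroup of $G$ whose Lie algebra meets $\lie{p}$ in a plane. So $\pi:Y_J\rightarrow N$ is a conformal, totally geodesic immersion; let $E_0$ be its area. Every holomorphic map to $Y_J$ is horizontal, so $\Hor(Y_J)$ is the space of based rational functions. This has one path component for each degree $d\ge0$, and a function of degree $d$ gives a harmonic map of energy $dE_0$. The first statement now follows from Theorem \ref{lef}.

Suppose $N$ is Hermitian, so that $J=\{0,j\}$. In type $A_n$ the neighbours of the node $0$ are the nodes $1$ and $n$, and these give $N=\CP^n$. In the other types the unique neighbour of $0$ has coefficient $2$ in the highest root, so it is not $j$. Hence under our hypothesis the two nodes are not joined, and $Y_J=\CP^1\times\CP^1$. Again every holomorphic map to $Y_J$ is horizontal, and $\pi$ is a totally geodesic immersion.

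Choose the sign of the complex structure so that $\lie{p}^{1,0}$ is spanned by the roots of $G$ in which $\alpha_j$ has coefficient $1$. The vectors $f_0$ and $f_j$ are $\lambda^{-1}$ times root vectors for the highest root and for $-\alpha_j$, and these lie in $\lie{p}^{1,0}$ and $\lie{p}^{0,1}$ respectively. So the two factors of $Y_J$ are mapped orthogonally, the first holomorphically and the second antiholomorphically. Both roots are long, so the two spheres have the same area $E_0$. The space $\Hor(Y_J)$ has one path component for each bidegree $(d',d'')$, and on it $E$ and $\int\varphi^*\omega$ take the stated values. These two invariants determine $(d',d'')$, and Theorem \ref{lef} completes the proof.
\end{prf}

Since the invariants take discrete values, the path components are also the connected components.

\begin{rmk} A harmonic sphere in an arbitrary compact symmetric space lifts to the universal covering. There it is constant in the Euclidean factor and harmonic in each irreducible factor. So the set of components is a product of the sets in Theorem \ref{main}, divided by the action of the covering group.
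\end{rmk}

\section{Examples}

In the following we take $z_0=\infty\in S^2$ and use larger sets $S$.

\subsection{Lie groups}

Let $N=H$ be a compact, simply connected, simple group. The totally geodesic sphere of Theorem \ref{main} is, up to translation, the equator of the subgroup $SU(2)$ belonging to the highest root. The number $d$ is the integer that appears in \cite{Hit}, Theorem 4. So Hitchin's Wess-Zumino integral is a complete deformation invariant, however large the uniton number of the map may be. We can say more.

\begin{prp} If $H$ is not isomorphic to $Sp(n)$ for any $n\ge1$, every component of $\Harm(S^2,H)$ is simply connected.
\end{prp}
\begin{prf} In the extended diagram of such a group the node $0$ is joined to some node $i$ by a simple edge, and there are at least three nodes. Take $S=\{0,i\}$. Then $Y_S=\CP^2$ and all its holomorphic curves are horizontal. A based curve of degree $d>0$ is a triple of polynomials with no common root, one monic of degree $d$ and two of lower degree. These triples form the complement in $\C^{3d}$ of a subvariety of codimension two, which is simply connected. Now use the surjectivity on $\pi_1$ in Theorem \ref{lef}, together with $\Harm(S^2,H)=H\times\Harm_*(S^2,H)$.
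\end{prf}

\subsection{Unitary groups and Grassmannians}

We first recall a standard description of rational curves in Grassmannians \cite{MH}. A based holomorphic map of degree $d$ from $S^2$ to the Grassmannian of $u$-planes in $\C^{u+v}$ is the graph of a matrix function
$$C(z-A)^{-1}B,$$
where $A,B,C$ have sizes $d\times d$, $d\times u$ and $v\times d$. The triple must be {\it minimal}: no left eigenvector of $A$ is annihilated by $B$, and no right eigenvector by $C$. The minimal triples form a principal $GL(d,\C)$-bundle over the space of such maps.

The two ways of failing to be minimal have complex codimension at least $u$ and $v$. So if $u,v\ge a$, the space of minimal triples is $(2a-2)$-connected. The space of maps then has
\begin{equation}
\pi_k\cong\pi_{k-1}(U(d))\qquad(1\le k\le 2a-2).
\label{stable}
\end{equation}
The appearance of $BU(d)$ for holomorphic spheres is well known; see for example \cite{CLS}. It persists for harmonic spheres.

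\begin{thm} For $a=[n/2]$ and $1\le k\le 2a-2$, the component of $\Harm_*(S^2,SU(n))$ of degree $d$ has
$$\pi_k\cong\pi_{k-1}(U(d)).$$
If $N$ is the Grassmannian of $p$-planes in $\C^{p+q}$ with $2\le p\le q$, then for $a=[p/2]$ and $1\le k\le 2a-2$ the component of $\Harm_*(S^2,N)$ labelled by $(d',d'')$ has
$$\pi_k\cong\pi_{k-1}(U(d')\times U(d'')).$$
\end{thm}
\begin{prf} For $SU(n)$ the diagram is a cycle with nodes $0,\dots,n-1$, and $J=\{0\}$. Let $S$ be the complement of the node $a$. Then $c=a+1$, and $Y_S$ is a Grassmannian with $\{u,v\}=\{a,n-a\}$. All its holomorphic curves are horizontal, and $Y_J$ is a line in it, so the two notions of degree agree. Theorem \ref{lef} gives an isomorphism on $\pi_k$ for $k\le 2a-2$, and we apply (\ref{stable}).

In the second case the diagram is a cycle of length $p+q$ and $J=\{0,p\}$. Remove the nodes $[p/2]$ and $p+[q/2]$. Again $c=a+1$. Now $S$ consists of two chains, each containing one node of $J$, and $Y_S$ is a product of two Grassmannians with $u,v\ge a$. The same argument applies.
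\end{prf}

\subsection{Higher genus}

Theorem \ref{lef} made no assumption on the genus of $\Sigma$. Suppose $N$ is not Hermitian and take $S=J$. Then the path components of the part of $\Harm_*(\Sigma,N)$ of energy $dE_0$ correspond bijectively to those of the space of based holomorphic maps $\Sigma\rightarrow\CP^1$ of degree $d$, and no other energies occur. In particular, a harmonic map with trivial holonomy and energy $dE_0$ exists if and only if $\Sigma$ has a meromorphic function of degree $d$. The least energy of a non-constant such map is $E_0$ times the gonality of $\Sigma$.

This says nothing about harmonic maps whose flat connections do have holonomy, such as the Clifford torus. Their curves in $X$ are defined only on the universal covering of $\Sigma$, and are equivariant under loops which need not preserve $O_S$. By the higher genus formula in \cite{Hit}, their energy involves the holonomy of the Chern-Simons line bundle and need not be a multiple of $E_0$. They cannot in general be deformed to branched coverings of a sphere, and we leave their components undetermined.

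\end{document}
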